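\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\slk}{\mathrm{sl}}
\newcommand{\tb}{\mathrm{tb}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\HMhat}{\widehat{\mathit{HM}}}
\newcommand{\HMbar}{\overline{\mathit{HM}}}

\newtheorem{thm-main}{Theorem}
\newtheorem{cor-main}[thm-main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
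\numberwithin{equation}{section}

\begin{document}

\title{Contact width, complex disks, and the slice-ribbon conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smoothly slice knot whose contact width exceeds $-1$ is quasipositive, and therefore ribbon. In fact, a knot of width greater than $-1$ bounds a complex disk as soon as the correction term of its $(+1)$-surgery vanishes, and this fails at width exactly $-1$. We also give a version for links, a uniqueness theorem for the disks, and a slice-Bennequin inequality for contact width.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Equality in a Bennequin-type inequality is expected to come from a positive surface. Hayden \cite{Hay17} identified the strongly quasipositive links in an open book with the boundaries of Legendrian ribbons, and discussed the conjecture that these are the only links for which the Bennequin-Eliashberg bound is sharp. For link types in $S^3$, this conjecture has now been proved by Iida and Suzuki \cite{IS26}.

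The four-dimensional counterpart asks whether equality in Rudolph's slice-Bennequin bound $\slk\le 2g_4-1$ \cite{Rud93} forces quasipositivity. It is open even for disks: \emph{a smoothly slice transverse knot with $\slk=-1$ is conjectured to be quasipositive.} See Breen and Zupan \cite[Conjectures 1.1 and 1.3]{BZ26}, who relate this to a conjecture of Cornwell, Ng, and Sivek on Lagrangian disks \cite{CNS16}. Since a quasipositive slice knot is ribbon, the conjecture contains a case of the slice-ribbon conjecture. The standard results on the latter, such as \cite{Lis07,GJ11}, obstruct sliceness for all but an explicit list of knots in a family, and then exhibit ribbon disks for the list.

Here we obtain a ribbon disk from a general existence theorem for holomorphic curves. Recall that the \textbf{contact width} $w(K)$ of Etnyre and Honda \cite{EH05} is the supremum of the dividing slopes of the solid tori with convex boundary in $(S^3,\xi_\st)$ that represent $K$. It lies between $\overline{\tb}(K)$ and $\overline{\tb}(K)+1$. Write $d$ for the Ozsv\'ath-Szab\'o correction term \cite{OS03}.

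\begin{thm-main}\label{thm:knots}
Let $K\subset S^3$ be a knot with $w(K)>-1$. The following are equivalent:
\begin{enumerate}
\item $d(S^3_1(K))=0$;
\item $K$ is smoothly slice;
\item $K$ is ribbon;
\item $K$ is quasipositive and bounds a complex disk.
\end{enumerate}
\end{thm-main}

Thus the slice-ribbon conjecture holds for these knots, and a single computable number decides which of them are slice. Theorem~\ref{thm:knots} follows from a statement about individual transverse links. Call a transverse link \textbf{wide} if its components have disjoint standard neighborhoods of slope greater than $-1$ (Definition~\ref{def:wide}).

\begin{thm-main}\label{thm:links}
Let $T=T_1\cup\dots\cup T_\mu$ be a wide transverse link in $(S^3,\xi_\st)$ whose pairwise linking numbers vanish. If $d(S^3_1(T_i))=0$ for every $i$, then $T$ bounds disjoint symplectic disks in $B^4$, and these are unique up to isotopy through such disks. In particular, $T$ is ribbon and is transversely isotopic to a quasipositive braid.
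\end{thm-main}

The proof uses the width to attach $(-1)$-framed symplectic handles to the ball along $T$. The correction term forces a symmetry of Seiberg-Witten invariants, from which Taubes' work produces an exceptional sphere through each handle. We then cut the spheres open.

\begin{remark}
The model for this argument is Taubes' theorem that a smooth $(-1)$-sphere in a closed symplectic four-manifold with $b^+>1$ is homologous, up to sign, to a symplectic one \cite{Tau96}. The handles are those of Gay \cite{Gay02}, which we build with Lerman's symplectic cut \cite{Ler95}. In a related direction, Conway, Etnyre, and Tosun \cite{CET21} obtain Lagrangian disks from symplectic fillings of contact $(+1)$-surgeries. We do not prove the full conjecture stated above: slice knots with $\overline{\slk}=-1$ and $w\le-1$ are out of reach of our method.
\end{remark}

We record three consequences. First, the width can be bounded below using a single Legendrian front, which gives a criterion that does not mention convex tori.

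\begin{cor-main}\label{cor:cables}
If $K$ is slice and some cable $K_{p,q}$ with $p\ge2$ and $q/p>-1$ satisfies $\overline{\tb}(K_{p,q})\ge pq$, then $K$ is ribbon.
\end{cor-main}

Second, the slice-Bennequin inequality extends from $\overline{\tb}$ to the width, and every exception to it is quasipositive.

\begin{cor-main}\label{cor:width}
Every knot $K\subset S^3$ either satisfies $w(K)\le 2g_4(K)-1$ or bounds a complex disk.
\end{cor-main}

Exceptions other than the unknot were found by Yasui \cite{Yas16} and McCullough \cite{McC23}. In \S\ref{subsec:examples} we show that they realize the Alexander polynomial of every slice knot. We also show that Theorem~\ref{thm:knots} fails for $w(K)=-1$.

Third, apart from linking numbers, the topological hypothesis in Theorem~\ref{thm:links} concerns only the individual components.

\begin{cor-main}
A wide transverse link whose pairwise linking numbers vanish is a ribbon link if and only if each of its components is a slice knot. \hfill$\square$
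\end{cor-main}

\subsection*{Organization}
Background on symplectic surfaces, contact width, and Seiberg-Witten theory is collected in \S\ref{sec:prelim}. Theorems~\ref{thm:knots} and~\ref{thm:links} are proved in \S\ref{sec:main}. The remaining corollaries and the examples appear in \S\ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Symplectic surfaces and quasipositivity}
On $\cc^2$ let $\lambda=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$ and $\omega=d\lambda$, so that $\xi_\st=\ker\lambda|_{S^3}$. Transverse links are oriented by $\lambda$. The \textbf{cone} on a subset of $S^3$ is the union of the open rays through it. A symplectic surface in $B^4$ bounded by a transverse link is always required to agree with the cone on that link near $S^3$.

A braid is \textbf{quasipositive} if it is a product of conjugates of the positive Artin generators. Such a factorization determines a ribbon surface bounded by the closure. Rudolph showed that this surface is isotopic to a piece of a complex curve \cite{Rud83}, and that it maximizes Euler characteristic among smooth oriented surfaces in $B^4$ with the same boundary and no closed components \cite{Rud93}. For a slice link it is therefore a union of disks. Hence a quasipositive slice link is ribbon and bounds complex disks.

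\begin{theorem}[Boileau-Orevkov \cite{BO01}]\label{thm:BO}
A transverse link that bounds an embedded symplectic surface in $B^4$ is transversely isotopic to the closure of a quasipositive braid.
\end{theorem}

\subsection{Standard neighborhoods and contact width}
On the boundary of a neighborhood of a knot, a curve made of $p$ Seifert longitudes and $q$ meridians has \textbf{slope} $q/p$. For $R>0$ put
\[
N_R=S^1\times\{re^{i\phi}: r^2\le R\},\qquad \alpha_0=d\theta+r^2\,d\phi,
\]
where $\theta\in\mathbb{R}/2\pi\zz$ is the coordinate on $S^1$. If $N_R$ is contact embedded in $S^3$ with product framing $f$, then the characteristic foliation of its boundary has slope $f-1/R$.

\begin{definition}\label{def:wide}
Let $n\in\zz$. A transverse link \textbf{has width greater than $n$} if its components are the cores of disjoint coorientation-preserving contact embeddings of $N_R$, where $R>1$ and each product framing is $n+1$. When $n=-1$ we call the link \textbf{wide}.
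\end{definition}

\begin{example}\label{ex:unknot}
For every $R$, the set $\{|z_2|^2\le R|z_1|^2\}\subset S^3$ is a copy of $N_R$ with product framing $0$. So the standard transverse unknot is wide.
\end{example}

\begin{lemma}\label{lem:width}
If $w(K)>n$ for an integer $n$, then $K$ has a transverse representative of width greater than $n$.
\end{lemma}

\begin{proof}
We use the classification of tight solid tori \cite{Hon00}. A solid torus with convex boundary of slope greater than $n$ contains a concentric one with two dividing curves of slope $n+1/k$, for some $k\ge2$. There are exactly two tight structures with this boundary condition. Both are contactomorphic to a small perturbation of $N_{k/(k-1)}$ with product framing $n+1$, and they correspond to the two orientations of the core. The perturbed model contains $N_R$ for some $R>1$.

This gives the required representative of $K$ or of its reverse. In the second case, precompose the embedding with $(\theta,\phi)\mapsto(-\theta,-\phi)$ and postcompose it with complex conjugation of $S^3$. The latter is smoothly isotopic to the identity and reverses the coorientation of $\xi_\st$.
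\end{proof}

\subsection{Seiberg-Witten theory}
Let $\s_\omega$ denote the canonical spin$^c$ structure of a symplectic four-manifold. Its formal dimension is zero.

\begin{theorem}[Taubes \cite{Tau94,Tau96}]\label{thm:taubes}
Let $(Z,\omega)$ be a closed symplectic four-manifold with $b^+(Z)\ge2$. Then $\SW(\s_\omega)=\pm1$. If $B\in H_2(Z)$ is nonzero and $\SW(\s_\omega+\PD(B))\ne0$, then for every compatible almost complex structure $J$ the class $B$ is a positive integer combination of the classes of closed irreducible $J$-holomorphic curves.
\end{theorem}

\begin{theorem}[Etnyre-Honda \cite{EH02}]\label{thm:caps}
Every closed connected contact three-manifold has a concave symplectic filling with $b^+\ge2$.
\end{theorem}

We also use monopole Floer homology over $\ff=\zz/2$ \cite{KM07}. To an integer homology sphere $Y$ it assigns graded $\ff[[U]]$-modules, with $\deg U=-2$, and a map $p_*\colon\HMhat(Y)\to\HMbar(Y)$. We shift degrees so that $\HMhat(S^3)=\ff[[U]]$ with $1$ in degree zero. The largest degree of a homogeneous element not killed by $p_*$ is a rational homology cobordism invariant. It equals $d(Y)$ by the equivalence of monopole and Heegaard Floer homology; see \cite{LRS21} for the references. We need the following properties \cite[\S\S3.4--3.6, 27, 39]{KM07}.

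\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} A spin$^c$ cobordism $(M,\s)$ between homology spheres induces $U$-equivariant maps on $\HMhat$ and $\HMbar$. They commute with $p_*$, respect composition, and depend only on the diffeomorphism type of $(M,\s)$ rel boundary.
\item\label{F2} If $b_1(M)=b^+(M)=0$, then these maps have degree $(c_1(\s)^2+b_2(M))/4$, and the map on $\HMbar$ is an isomorphism.
\item\label{F3} Suppose a closed manifold splits along a homology sphere as $X\cup Z'$ with $b^+(Z')\ge2$, and $\s$ has formal dimension zero. Then $\SW(\s)\bmod 2$ is the value on $\HMhat(X\setminus B^4,\s)(1)$ of a linear functional that depends only on $(Z',\s|_{Z'})$.
\end{enumerate}

\section{From correction terms to symplectic disks}\label{sec:main}

\subsection{A symmetry of Seiberg-Witten invariants}
The \textbf{$n$-trace} of a link is obtained by attaching an $n$-framed 2-handle to $B^4$ along each component. The first step shows that, when the correction term vanishes, the generator of the $(-1)$-trace behaves like a $(-1)$-sphere. The Heegaard Floer analogue can be read off from the surgery formula of \cite{OS08}.

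\begin{lemma}\label{lem:symmetry}
Let $K$ be a knot with $d(S^3_1(K))=0$. Suppose its $(-1)$-trace $X$ is embedded, preserving orientation, in a closed four-manifold $Z$ with $b^+(Z)\ge2$, and let $A$ generate $H_2(X)$. If $\s$ has formal dimension zero and $k=\langle c_1(\s),A\rangle$, then
\[
\SW(\s+k\,\PD(A))\equiv \SW(\s)\pmod 2.
\]
\end{lemma}

\begin{proof}
View $X\setminus B^4$ as a cobordism $X^\circ$ from $S^3$ to $S^3_{-1}(K)$. For odd $j$, let $\s_j$ be its spin$^c$ structure with $\langle c_1,A\rangle=j$, and put $x_j=\HMhat(X^\circ,\s_j)(1)$. The two spin$^c$ structures in the statement agree outside $X$, have the same formal dimension, and restrict to $\s_k$ and $\s_{-k}$. By \ref{F3} it is enough to show that $x_k=x_{-k}$.

Let $X'$ be the punctured $(+1)$-trace of $K$ with its orientation reversed, viewed as a cobordism from $S^3_1(K)$ to $S^3$. Its second homology is generated by a class $A'$ of square $-1$. Let $\mathfrak t_j$ be its spin$^c$ structure with $\langle c_1,A'\rangle=j$. By hypothesis there is an element $y\in\HMhat(S^3_1(K))$ of degree zero with $p_*y\neq0$. By \ref{F1} and \ref{F2}, its image under $(X',\mathfrak t_j)$ is nonzero of degree $(1-j^2)/4$. Thus
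\begin{equation}\label{eq:y}
\HMhat(X',\mathfrak t_j)(y)=U^{(j^2-1)/8}.
\end{equation}

In the composite $M=X'\cup_{S^3}X^\circ$, the cores of the two handles join along $K$ to form a smoothly embedded sphere. With a suitable sign for $A'$, its class is $A-A'$, so it has square $-2$. The Dehn twist about this sphere is a diffeomorphism of $M$ rel boundary that exchanges $A$ and $A'$. Since $H_1(M)=0$, it exchanges the spin$^c$ structures $(\mathfrak t_1,\s_j)$ and $(\mathfrak t_j,\s_1)$. These therefore induce the same map. Evaluating on $y$ and using \eqref{eq:y} gives
\[
x_j=U^{(j^2-1)/8}\,x_1
\]
for every odd $j$. The right side is unchanged when $j$ is replaced by $-j$.
\end{proof}

\begin{remark}
If $K$ is slice, then $A$ is represented by a smooth $(-1)$-sphere, and the lemma follows at once from the reflection in that sphere. So the implication from slice to ribbon does not use Floer homology.
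\end{remark}

\subsection{Cutting $\cc^2$ along a transverse link}\label{subsec:cut}
Fix an integer $n\neq0$. Let $T=T_1\cup\dots\cup T_\mu$ be a transverse link of width greater than $n$ whose pairwise linking numbers vanish, with neighborhoods $N_i\cong N_R$ as in Definition~\ref{def:wide}. We build a symplectic model of the $n$-trace in which the complement of the cocores is an open subset of $\cc^2$.

Choose a contact form $\alpha$ for $\xi_\st$ equal to $\alpha_0$ on every $N_i$. On $\cc^2\setminus\{0\}$ we can write $\lambda=a\alpha$, where $\alpha$ is pulled back radially and $a$ is positive and homogeneous of degree two. On the cone over $N_i$ put $b=ar^2$ and $H=a-b$, so that
\[
\lambda=a\,d\theta+b\,d\phi,\qquad \omega=dH\wedge d\theta+db\wedge d(\theta+\phi).
\]
Let $V_i$ be the subset $\{H\ge1\}$ of this cone. Since $H=a(1-r^2)$ and $R>1$, the set $V_i$ is closed in $\cc^2$ and lies in the interior of the cone. This is where the width is used. The functions
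\[
z=\sqrt{2(1-H)}\;e^{-i\theta},\qquad u=\sqrt{2b}\;e^{i(\theta+\phi)}
\]
define a symplectomorphism from $\{0<H<1\}$ onto $\{0<|z|^2<2\}\times\cc$. Use it to glue a copy of $\{|z|^2<2\}\times\cc$ to $\cc^2\setminus\bigcup_j V_j$ for each $i$. The result is a symplectic manifold $(\widehat W,\omega)$. It contains properly embedded symplectic planes $C_i=\{z=0\}$, whose union $C$ satisfies
\begin{equation}\label{eq:complement}
\widehat W\setminus C=\cc^2\setminus\textstyle\bigcup_i V_i .
\end{equation}
In the $i$th chart, what remains of the cone on $T_i$ is given by $u=0$.

\begin{proposition}\label{prop:cut}
The manifold $\widehat W$ is the completion $W\cup([0,\infty)\times Y)$ of a strong symplectic filling $W$ of a connected contact manifold $Y$, and $C$ is translation invariant in the end. Moreover, $W$ is diffeomorphic to the $n$-trace of $T$. The generators $A_i$ of the traces of the $T_i$ can be oriented so that
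\[
A_i\cdot A_j=n\delta_{ij},\qquad A_i\cdot C_j=\delta_{ij},\qquad \omega(A_i)=2\pi.
\]
\end{proposition}

\begin{proof}
The function $a$ extends over each chart as $1-\frac12|z|^2+\frac12|u|^2$. With $a(0)=0$, it is a proper function on $\widehat W$, and $\{a\le\frac12\}$ is a ball. Outside this ball it has one critical point in each chart, of index two, and no others. The descending disk $\{u=0\}$ is attached along $T_i$. Its framing is given by the curves on which $\theta+\phi$ is constant, so it equals $(n+1)-1=n$. Hence $\{a\le a_0\}$ is the $n$-trace for every $a_0>1$. The class $A_i$ is carried by the closure in $\widehat W$ of the truncated cone $\{b=0,\ a<1\}$ on $T_i$. This cone has area form $da\wedge d\theta$, and the three formulas follow.

It remains to find a Liouville form near infinity. Let $\eta$ be a closed 1-form on $S^3\setminus T$ with period $2\pi/n$ on every meridian. Since the linking numbers vanish, we may arrange that $\eta=\frac{n+1}{n}\,d\theta+\frac1n\,d\phi$ on each $N_i\setminus T_i$. Pull $\eta$ back radially and set $\lambda'=\lambda-\eta$. In the charts,
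\begin{equation}\label{eq:liouville}
\lambda'=\tfrac12|z|^2\,d\arg z+\left(\tfrac12|u|^2-\tfrac1n\right)d\arg u .
\end{equation}
Since $u\neq0$ where $a>1$, the form $\lambda'$ is a smooth primitive of $\omega$ on $\{a>1\}\subset\widehat W$. By \eqref{eq:liouville}, its Liouville field $L$ is tangent to $C$.

Let $\mathcal R$ be the Reeb field of $\alpha$, lifted to the level sets of $a$ in $\cc^2\setminus\{0\}$. Then $\iota_{\mathcal R}\omega=-da$, so
\[
da(L)=\lambda'(\mathcal R)=a-\eta(\mathcal R).
\]
The function $\eta(\mathcal R)$ is constant on each $N_i\setminus T_i$, hence bounded. For large $a_0$ we therefore have $a/2\le da(L)\le 2a$ on $\{a\ge a_0\}$. It follows that $W=\{a\le a_0\}$ is a strong filling of its boundary $Y$, and that the flow of $L$ identifies $\{a\ge a_0\}$ with $[0,\infty)\times Y$.
\end{proof}

\subsection{Exceptional spheres}
For the rest of this section, $T$ is as in Theorem~\ref{thm:links} and $n=-1$. Fix a translation-invariant compatible almost complex structure on $[0,\infty)\times Y$ for which $C$ is holomorphic. Call a compatible almost complex structure on $\widehat W$ \textbf{admissible} if it extends this one and makes all of $C$ holomorphic. The space of admissible structures is nonempty and connected. We use positivity of intersections, the adjunction formula, and the monotonicity lemma for holomorphic curves; see \cite{MS12,AL94}.

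\begin{proposition}\label{prop:spheres}
For every admissible $J$, each class $A_i$ is represented by a unique embedded $J$-holomorphic sphere $E_i\subset\widehat W$. These spheres are pairwise disjoint. The sphere $E_i$ meets $C$ in exactly one point, which lies on $C_i$, and the intersection is transverse and positive.
\end{proposition}

\begin{proof}
Fix a concave filling of $Y$ with $b^+\ge2$, using Theorem~\ref{thm:caps}. For $\tau>0$, glue a rescaled copy of it to $W\cup([0,\tau+1]\times Y)$. This gives a closed symplectic manifold $Z_\tau$. Extend $J$ over it compatibly.

Put $k_i=\langle c_1(\widehat W),A_i\rangle$. This integer is odd and does not depend on $\tau$. By Lemma~\ref{lem:symmetry} and Theorem~\ref{thm:taubes}, the invariant $\SW(\s_\omega+k_i\PD(A_i))$ is odd, and so $k_iA_i$ is a positive combination of irreducible $J$-holomorphic curves in $Z_\tau$. Their total area is $2\pi k_i$. In particular, $k_i\ge1$ for every $i$.

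Now fix $i$. Since $k_iA_i\cdot A_i\ne0$, one of these curves, say $E$, has $E\cdot A_i\neq0$. In particular $E$ meets $W$. The neck $[\tau,\tau+1]\times Y$ is a copy of $[0,1]\times Y$ with the same almost complex structure and with symplectic form multiplied by $e^\tau$. By monotonicity, a curve crossing this neck has area at least $ce^\tau$, where $c>0$ does not depend on $\tau$. Take $\tau$ so large that $ce^\tau>2\pi k_i$. Then the connected curve $E$ cannot cross the neck, so it lies in $\widehat W$.

Write $[E]=\sum m_jA_j$ in $H_2(\widehat W)$. Each $m_j=E\cdot C_j$ is nonnegative, and $m_i\neq0$. The adjunction formula reads
\[
2g+2\delta-2=E\cdot E-\langle c_1,E\rangle=-\sum_j(m_j^2+k_jm_j),
\]
where $g$ is the genus of $E$, and $\delta\ge0$ vanishes exactly when $E$ is embedded. The left side is at least $-2$, while every nonzero $m_j$ contributes at most $-2$ to the right side. Hence $m_i=k_i=1$, all other $m_j$ vanish, and $g=\delta=0$. So $E_i=E$ is an embedded sphere in the class $A_i$. The remaining claims follow from positivity of intersections and the intersection numbers in Proposition~\ref{prop:cut}.
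\end{proof}

\subsection{From spheres to disks}

\begin{proof}[Proof of Theorem~\ref{thm:links}]
Choose an admissible $J$ and take the spheres $E_i$ from Proposition~\ref{prop:spheres}. We modify each one in a thin neighborhood of $C_i$, disjoint from the other spheres, so that it agrees with $\{u=0\}$ near $C_i$.

Let $(0,u_0)$ be the point of $E_i\cap C_i$. Choose a compactly supported Hamiltonian $h(u)$ whose time-one map takes $u_0$ to $0$, and a cutoff function $\chi$ with small support that equals $1$ near $0$. The time-one map of $\chi(|z|^2)h(u)$ preserves $C_i$ and moves the intersection point to $(0,0)$.

In a small polydisk about this point, the sphere is now a graph $u=g(z)$ with $g(0)=0$. It is symplectic and meets $C_i$ positively, so $1+\det dg>0$. For small $\epsilon,\epsilon'>0$, choose $\psi\colon[0,\infty)\to[0,1]$ that vanishes near $0$, equals $1$ on $[\epsilon,\infty)$, and satisfies $|s\psi'(s)|\le\epsilon'$. Replace $g$ by $\tilde g(z)=\psi(|z|)g(z)$. Since $g(z)=O(|z|)$,
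\[
1+\det d\tilde g=1+\psi^2\det dg+O(\epsilon')\ \ge\ \min(1,\,1+\det dg)-O(\epsilon').
\]
This is positive for small $\epsilon'$, so the modified sphere is still embedded and symplectic.

By \eqref{eq:complement}, the sets $E_i\setminus C$ are now disjoint symplectic open disks in a bounded part of $\cc^2\setminus\bigcup_j V_j$. Near its end, $E_i\setminus C$ coincides with the part of the cone on $T_i$ just below the level $a=1$. The rest of that cone, where $a\ge1$, lies in $V_i$ and so misses all of the disks. Adjoining these pieces gives disjoint properly embedded symplectic planes in $\cc^2$ that agree with the cone on $T$ outside a compact set. Intersecting with a large ball and rescaling, we obtain disjoint symplectic disks in $B^4$ bounded by $T$. By Theorem~\ref{thm:BO} and the discussion before it, $T$ is quasipositive and ribbon.

For uniqueness, let $D_0$ and $D_1$ be two systems of disjoint symplectic disks bounded by $T$. Shrink them into $\{a<1\}$ and extend them by the cone on $T$. This gives two systems of symplectic spheres in $W$, in the classes $A_i$, which meet $C$ orthogonally. Choose admissible structures $J_0$ and $J_1$ making them holomorphic, and join these by a smooth path $J_t$ of admissible structures. Proposition~\ref{prop:spheres} gives unique spheres $E_{i,t}$ for every $t$. An embedded holomorphic sphere with $c_1=1$ is automatically regular \cite{HLS97}, so the implicit function theorem and uniqueness show that $E_{i,t}$ depends smoothly on $t$.

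The modification above can be made for all $t\in[0,1]$ at once. Take $h_t$ to be a fixed cutoff of the linear Hamiltonian that translates by $-u_0(t)$, and choose $\chi$ and $\psi$ uniformly by compactness. Nothing changes for $t=0,1$, since there $u_0=0$ and $g=0$. We obtain an isotopy of symplectic disks between the conical extensions of rescaled copies of $D_0$ and $D_1$. Undoing the rescaling gives an isotopy from $D_0$ to $D_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:knots}]
The implications $(4)\Rightarrow(3)\Rightarrow(2)$ hold for all knots. If $K$ is slice, then $S^3_1(K)$ is homology cobordant to $S^3$, which gives $(1)$. Finally, Lemma~\ref{lem:width} provides a wide transverse representative of $K$, so $(1)\Rightarrow(4)$ follows from Theorem~\ref{thm:links}.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Cables and genus bounds}

\begin{proof}[Proof of Corollary~\ref{cor:cables}]
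After stabilizing, we have a Legendrian representative of $K_{p,q}$ with $\tb=pq$. Its contact framing agrees with the framing given by the cabling torus. The torus can therefore be made convex while keeping the Legendrian on it, and the dividing curves are then parallel to the Legendrian \cite{Hon00}. So $w(K)\ge q/p>-1$, and Theorem~\ref{thm:knots} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:width}]
Put $g=g_4(K)$ and suppose that $w(K)>2g-1$. If $g=0$, then $K$ bounds a complex disk by Theorem~\ref{thm:knots}. If $g\ge1$, apply Lemma~\ref{lem:width}, Proposition~\ref{prop:cut}, and Theorem~\ref{thm:caps} with $n=2g-1$. The $n$-trace of $K$ then embeds in a closed symplectic manifold with $b^+\ge2$. It contains a closed surface $\Sigma$ of genus $g$ with $\Sigma\cdot\Sigma=2g-1>0$. This contradicts the adjunction inequality $\Sigma\cdot\Sigma\le2g-2$ \cite{KM94}.
\end{proof}

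In particular, $w(K)=\overline{\tb}(K)$ whenever $\overline{\tb}(K)=2g_4(K)-1\ge1$.

\begin{remark}
If $K$ bounds a smooth disk in a rational homology ball, then $S^3_1(K)$ bounds a rational homology ball, so its correction term vanishes. Thus a rationally slice knot with $w(K)>-1$ is ribbon.
\end{remark}

\subsection{Examples}\label{subsec:examples}
Wide slice knots are plentiful. Like Yasui's examples \cite{Yas16}, the following ones come from Stein handle decompositions of the ball.

\begin{proposition}\label{prop:examples}
For every $f\in\zz[t]$ with $f(1)=1$ and every $\epsilon>0$, there is a slice knot $K$ with $w(K)>-\epsilon$ and Alexander polynomial $f(t)f(t^{-1})$.
\end{proposition}

\begin{proof}
Let $O$ be the standard transverse unknot, with its neighborhood $N_R$ from Example~\ref{ex:unknot}, where $1/R<\epsilon$. Let $x$ be a Legendrian unknot with $\tb=-1$ in a Darboux ball outside $N_R$. The group of the unlink $O\cup x$ is free on meridians $t$ and $m$ of $O$ and $x$. Write $f=\sum c_jt^j$ and put
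\[
\rho=\prod_j t^jm^{c_j}t^{-j}.
\]
Since $\sum c_j=1$, the word $\rho$ is the product of $m$ and conjugates of $t^{\pm1}$. It is therefore represented by a knot $y$ obtained from a meridian of $x$ by pushing fingers across $O$. In particular, $x\cup y$ is a Hopf link in $S^3$. Isotope $y$ off $N_R$ in the complement of $O\cup x$, and make it Legendrian.

Perform contact $(+1)$-surgery on $x$ and Legendrian surgery on $y$. The result is the boundary of a Stein domain with one 1-handle and one 2-handle \cite{DGS04}. These handles cancel smoothly, so the domain is diffeomorphic to $B^4$ and its boundary is $(S^3,\xi_\st)$ \cite{Eli92}. Let $K$ be the image of $O$. Both $x$ and $y$ have linking number zero with $O$, so the product framing of $N_R$ is still the Seifert framing. Hence $w(K)\ge-1/R>-\epsilon$.

The standard disk for $O$ survives as a slice disk for $K$. Its exterior is homotopy equivalent to the presentation complex of $\langle t,m\mid\rho\rangle$, whose Alexander module is $\zz[t^{\pm1}]/(f)$. The Alexander polynomial of $K$ is therefore $f(t)f(t^{-1})$ \cite{FM66}.
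\end{proof}

The strict inequality in Theorem~\ref{thm:knots} is necessary.

\begin{example}[A twisted Whitehead double]\label{ex:sharp}
Let $K$ be the $4$-twisted, positively clasped Whitehead double of the torus knot $T_{2,5}$. Doubling a Legendrian $T_{2,5}$ with $\tb=3$ gives the $3$-twisted double with $\tb=1$. Inserting one more full twist adds two negative crossings to the front and no cusps, so $w(K)\ge\overline{\tb}(K)\ge-1$.

Since $4\ge2\tau(T_{2,5})$, the Ozsv\'ath-Szab\'o invariant $\tau(K)$ vanishes \cite{Hed07}. A genus one knot with $\tau=0$ is $\nu^+$-equivalent to the unknot \cite{Sat23}, so $d(S^3_1(K))=0$. But $K$ has determinant $17$, which is not a square, so it is not slice. Theorem~\ref{thm:knots} now shows that $w(K)=-1$.
\end{example}

The correction term therefore cannot detect disks at width $-1$. The case of the four-dimensional sharpness conjecture closest to our result is the following.

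\begin{question}
Is every smoothly slice knot with $w(K)=-1$ quasipositive?
\end{question}

\end{document}
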